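\documentclass[12pt,reqno]{amsart}

\usepackage[vmargin=1in,hmargin=1.2in]{geometry}
\usepackage{amsfonts, amssymb, amsmath, amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\SSS}{\mathcal S}
\newcommand{\XX}{\mathcal X}
\newcommand{\FF}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\operatorname{loc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Measures with wave front set in an analytic cone]{On the regularity, dimension and pullback of measures with wave front set in an analytic cone}
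\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a closed conic subset of $U\times(\RR^n\backslash\{0\})$ with real analytic fibres, and let $\kappa$ be the largest dimension of a linear subspace lying in a fibre. We show that every positive element of $\DD'^{r,p}_L(U)$ belongs to $W^{r,p}_{\loc}(U)$ when $1<p\leq2$ and $r<-\kappa(1-1/p)$, and that every measure with wave front set in $L$ has Hausdorff dimension at least $n-\kappa$. The same method proves the conjecture of Arroyo-Rabasa, De Philippis, Hirsch and Rindler and of Rai\c t\u a on the dimension of measures satisfying a linear system of PDEs. We also find the exact range of the $L^1$ trace inequality for such measures and deduce a pullback theorem at the endpoint $p=1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $U\subseteq\RR^n$ be open and let $\DD'_L(U)$ be the space of distributions with wave front set in the closed conic set $L$. H\"ormander's theorem \cite[Theorem 8.2.4]{hor} defines the pullback by a smooth map $f$ on $\DD'_L(U)$ whenever $L$ avoids the set of normals $\mathcal N_f$. Pilipovi\'c and Prangoski \cite{PP} proved an $L^2$-Sobolev version of it. With Tuti\'c \cite{PPT}, they introduced the spaces $\DD'^E_L(U)$, in which the regularity outside $L$ is measured by a Banach space $E$. For $E=W^{r,p}(\RR^n)$, $1<p<\infty$, they showed that a map of constant rank $k$ costs at most $(n-k)/p+\varepsilon$ derivatives. This theory stops short of $p=1$, because homogeneous multipliers do not act on $L^1$ \cite{DPP}. At that endpoint the shape of $L$ begins to matter: a measure with a small wave front set cannot be very concentrated. The purpose of this article is to determine how concentrated it can be.

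The pullback supplies both the known estimate and the known examples. Suppose that $L=U\times(\Lambda\backslash\{0\})$ and let $W$ be a linear subspace. If $W\cap\Lambda=\{0\}$, the elements of $\DD'_L(U)$ restrict to the planes parallel to $W^{\perp}$, smoothly with respect to the plane. A positive element therefore has dimension at least $\dim W$. If instead $W\subseteq\Lambda$, the pullback of $\delta$ by the projection onto $W$ is a measure in $\DD'_L(U)$ of dimension $n-\dim W$. The gap between these two facts can be very large. The zero set of a generic real form of odd degree $m\geq2n$ meets every two-dimensional subspace non-trivially and contains none, so the two numbers are $1$ and $n-1$.

The study of such measures goes back to the microlocal F. and M. Riesz theorem of Brummelhuis \cite{Bru} and to Roginskaya and Wojciechowski \cite{RW}. The lower bound above was proved for general measures by Ayoush and Wojciechowski \cite{AW}. For vector measures satisfying a linear system $\mathcal A\mu=0$, the corresponding bound is due to Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}, who built on \cite{DR}. It is sharp for first order systems (see also \cite{AR}). They conjectured that, for every system, the smallest possible dimension is that of the flat examples; the same question was raised by Rai\c t\u a \cite{Rai}. Further lower bounds were obtained by Stolyarov \cite{Sto2}. As far as we know, the conjecture has remained open.

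We show that the flat examples are extremal whenever the fibres of $L$ are real analytic, which is the case for the characteristic set of every differential operator with smooth coefficients. Let $\kappa$ be the largest dimension of a linear subspace contained in a fibre. Theorem \ref{thm-pos} states that a positive distribution which is microlocally in $W^{r,p}$ outside $L$ belongs to $W^{r,p}_{\loc}$, provided that $1<p\leq2$ and $r<-\kappa(1-1/p)$. Theorem \ref{thm-wf} gives the bound $n-\kappa$ for the dimension of complex measures. Our main result is Theorem \ref{thm-pde}, which proves the conjecture for systems of any order and allows bounded measurable coefficients. Theorem \ref{thm-trace} identifies the exponents for which constrained measures satisfy the $L^1$ trace inequality; for divergence free fields this was done in \cite{RSS}, and related inequalities can be found in \cite{GRV}. It yields Theorem \ref{thm-pull}, a pullback theorem for $p=1$ with a loss of exactly $n-k$ derivatives, in which $\kappa<n-k$ takes the place of $L\cap\mathcal N_f=\emptyset$. The thresholds are optimal, and neither $p\leq 2$ nor the analyticity can be dropped (Remarks \ref{rem-flat}, \ref{rem-p}, \ref{rem-smooth} and \ref{rem-sharp}). We do not decide whether the measures in question vanish on all $\mathcal H^{n-\kappa}$-null sets.

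The main obstacle is that the bound $\nu(B(x,t))\leq Ct^{n-\kappa-\varepsilon}$ is false, even for positive solutions of a scalar equation (Remark \ref{rem-p}). We prove it in the mean square sense, by induction on $n$. The cone is cut into finitely many almost flat graphs. Between two consecutive scales, the part of $\int|\FF\nu|^2$ carried by one graph grows no faster than the energy of a projection of $\nu$ onto a hyperplane, and this projection is a positive measure of the same kind in one variable fewer. The argument is related in spirit to the local entropy averages of Hochman and Shmerkin \cite{HS}, with the nonlinearity placed on the frequency side. The reduction of vector measures to positive ones by compactness follows ideas from \cite{DR,Sto2}. In the last section we also use an idea from \cite{ASW,Sto1}: the scales at which this reduction fails are paid for by the growth of the $L^1$ norm of the regularised measure.

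\section{Preliminaries}

We write $\FF g(\xi)=\int e^{-ix\xi}g(x)dx$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The spectrum of $u\in\SSS'(\RR^n)$ is $\supp\FF u$. If it lies in a closed cone $\Lambda$, then $WF(u)\subseteq\RR^n\times\Lambda$ \cite[Lemma 8.1.7]{hor}. The letter $q$ always denotes the exponent conjugate to $p$, and $\Delta_l$, $l\geq0$, are the usual inhomogeneous Littlewood--Paley operators, with nonnegative symbols.

All measures are Radon measures. We write $\|\mu\|$ for the total mass of $|\mu|$ and $\mu(g):=\int g\cdot d\mu$, where the dot is bilinear. The dimension of $\mu$ is
\begin{equation*}
\dim\mu:=\inf\{\dim_HA\,|\, A\mbox{ is a Borel set and }|\mu|(A)>0\}.
\end{equation*}

Let $\XX_0(\RR^n)$ consist of the smooth functions which vanish near the origin and are positively homogeneous of degree $0$ outside some ball. By \cite[Lemma 3.1]{PPT}, $u\in\DD'^E_L(U)$ means that $\psi(D)(\varphi u)\in E$ for all $\varphi\in\DD(U)$ and $\psi\in\XX_0(\RR^n)$ with $(\supp\varphi\times\supp\psi)\cap L=\emptyset$. We only need the Besov spaces $E=B^s_{1,1}(\RR^n)$ and the Sobolev spaces $E=W^{r,p}(\RR^n)=\langle D\rangle^{-r}L^p(\RR^n)$; in the second case the notation is $\DD'^{r,p}_L(U)$. All these spaces contain $\DD'_L(U)$.

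\subsection{Analytic cones}

An \textit{analytic cone} in $\RR^n$ is a set of the form
\begin{equation*}
\Lambda=\{0\}\cup\{\xi\neq0\,|\, a(\xi)=0\},
\end{equation*}
where $a:\RR^n\backslash\{0\}\rightarrow\CC^d$ is real analytic and positively homogeneous of degree $0$. Zero sets of homogeneous polynomials are examples. The intersection of an analytic cone with a subspace is an analytic cone in that subspace. For any closed cone $\Lambda$ we put
\begin{equation*}
\kappa(\Lambda):=\max\{\dim W\,|\, W\subseteq\Lambda\mbox{ is a linear subspace}\}.
\end{equation*}
A closed conic set $L\subseteq U\times(\RR^n\backslash\{0\})$ \textit{has analytic fibres} if $L_x:=\{0\}\cup\{\xi\,|\,(x,\xi)\in L\}$ is an analytic cone for each $x\in U$. No regularity in $x$ is required. We set $\kappa(L):=\max_x\kappa(L_x)$.

Analyticity enters through the next lemma. It rests on the following theorem of Kurdyka \cite{Kur}: every bounded subanalytic subset of $\RR^n$ is a finite union of sets $S$ such that any $\xi,\eta\in S$ can be joined inside $S$ by a piecewise smooth curve of length at most $C_n|\xi-\eta|$, where $C_n$ depends only on $n$.

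\begin{lemma}\label{lem-flat}
Let $n\geq2$, let $\Lambda\neq\RR^n$ be an analytic cone and let $M\geq1$. Then $\Lambda\cap\overline{B(0,1)}$ is covered by finitely many sets, each of which is, in suitable orthonormal coordinates, the graph $\xi_n=h(\xi')$ of a $1/M$-Lipschitz function $h:\RR^{n-1}\rightarrow\RR$.
\end{lemma}

\begin{proof}
The set is compact and subanalytic, and its dimension is less than $n$ because $\mathbb S^{n-1}$ is connected. It is therefore a finite union of subanalytic manifolds $Y$ of dimension less than $n$. Put $\varepsilon:=1/(C_n(M+1))$ and choose a finite $\varepsilon$-net in $\mathbb S^{n-1}$. As $\tau$ runs through the net, the subanalytic sets
\begin{equation*}
Y_{\tau}:=\{\xi\in Y\,|\,|\tau\cdot e|\leq\varepsilon|e|\mbox{ for all }e\in T_{\xi}Y\}
\end{equation*}
cover $Y$. Apply Kurdyka's theorem to $Y_{\tau}$. If $\xi,\eta$ belong to one of the resulting pieces, integration along the connecting curve gives $|\tau\cdot(\xi-\eta)|\leq|\xi-\eta|/(M+1)$. In coordinates with $\tau=e_n$, this implies $|\xi_n-\eta_n|\leq|\xi'-\eta'|/M$. The piece is thus the graph of a $1/M$-Lipschitz function, which extends to $\RR^{n-1}$ with the same constant.
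\end{proof}

We will localise in the following way. Let $K$ be a compact set disjoint from a closed cone $\Lambda\ni0$. There is $\psi\in\XX_0(\RR^n)$ such that
\begin{equation}\label{psi}
\supp\psi\cap\Lambda=\emptyset\quad\mbox{and}\quad\psi=1\mbox{ on }\lambda K\mbox{ for all }\lambda\geq1.
\end{equation}
If $\Lambda=L_{x_0}$, then, as $L$ is closed, $(\supp\varphi\times\supp\psi)\cap L=\emptyset$ for every $\varphi$ supported sufficiently close to $x_0$.

\subsection{Weights and cubes}

Put $w(x):=\langle x\rangle^{-2n}$. Let $\PP$ be the set of positive measures $\nu$ on $\RR^n$ with $\nu(w)<\infty$, and let $\PP_{\Lambda}$ consist of those with spectrum in the cone $\Lambda$. Both sets are invariant under translations and positive dilations. A sequence of measures with $|\mu_i|(w)\leq1$ has a vaguely convergent subsequence, and this subsequence also converges on Schwartz functions.

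Fix a radial $\zeta\in\DD(B(0,3n))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B(0,2n)$. Fix also a radial nonnegative $\phi\in\SSS(\RR^n)$ with spectrum in $B(0,1/4)$ and $\phi\geq1$ on $B(0,3n)$. For $\nu\in\PP_{\Lambda}$, the function $\FF(\phi\nu)$ is continuous and
\begin{equation}\label{spec}
|\FF(\phi\nu)|\leq C\nu(w),\qquad\FF(\phi\nu)(\xi)=0\quad\mbox{if }\dist(\xi,\Lambda)>1/4.
\end{equation}

Given an integer $R\geq2$, let $\QQ_j$, $j\geq0$, be the family of cubes $Q=R^{-j}(z+[0,1)^n)$, $z\in\ZZ^n$. For such a cube and a function $g$ we write $g_Q(y):=g(R^jy-z)$. The children of $Q$ are the cubes of $\QQ_{j+1}$ contained in it, and $\mathcal C_R$ is the set of children of $[0,1)^n$. With constants independent of $R$,
\begin{equation}\label{tails}
\sum_{Q\in\mathcal C_R}(1-\zeta)w_Q\leq CR^{-n}w,\qquad\sum_{Q\in\mathcal C_R}w_Q\leq Cw.
\end{equation}
Indeed, $|Ry-z|\geq R|y|/2$ for these cubes when $|y|\geq2n$, and $\sum_{Q\in\QQ_j}w_Q\leq C$ everywhere.

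If $\theta,\widetilde\theta\in\DD(\RR^n\backslash\{0\})$ and $\widetilde\theta=1$ on $\supp\theta$, then $\langle u,(\FF\theta)_Q\rangle=\int(\FF\theta)_Q\,\widetilde\theta(R^{-j}D)u\,dx$ for $u\in\SSS'(\RR^n)$ and $Q\in\QQ_j$. H\"older's inequality gives
\begin{equation}\label{sample}
\Big(\sum_{Q\in\QQ_j}|\langle u,(\FF\theta)_Q\rangle|^p\Big)^{1/p}\leq CR^{-jn/q}\|\widetilde\theta(R^{-j}D)u\|_{L^p},\qquad1\leq p\leq2.
\end{equation}

\begin{lemma}\label{lem-energy}
Let $N>d$. Every finite positive measure $\sigma$ on $\RR^d$ satisfies
\begin{equation*}
\sum_{z\in\ZZ^d}\Big(\int\langle\lambda y-z\rangle^{-N}d\sigma(y)\Big)^2\leq C\lambda^{-d}\int_{|\xi|\leq\lambda}|\FF\sigma(\xi)|^2d\xi,\qquad\lambda>0.
\end{equation*}
\end{lemma}

\begin{proof}
By dilation we may take $\lambda=1$. Let $g:=\langle\cdot\rangle^{-N}*\chi$, where $\chi\neq0$ is an even nonnegative Schwartz function with spectrum in the unit ball. Since $\langle y-z\rangle^{-N}\leq Cg(x-y)$ for $x\in z+[0,1)^d$, the sum is at most $C\|g*\sigma\|_{L^2}^2$. Now apply Plancherel's theorem.
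\end{proof}

\begin{lemma}\label{lem-leb}
Let $\nu,\sigma$ be finite positive measures on $\RR^n$ and let $F\in L^1(\nu)$. For $\nu$-a.e. $x$, as $j\rightarrow\infty$ and $x\in Q\in\QQ_j$,
\begin{equation*}
\int w_Q|F-F(x)|d\nu=o(\nu(w_Q))\quad\mbox{and}\quad\sigma(w_Q)=O(\nu(w_Q)).
\end{equation*}
\end{lemma}

\begin{proof}
By the Besicovitch differentiation theorem, for $\nu$-a.e. $x$ both statements hold with $\mathbf 1_{B(x,t)}$, $t\rightarrow0$, in place of $w_Q$, and $\nu(B(x,t))\geq c_xt^n$ for small $t$. With $t=R^{-j}$, the function $w_Q$ is comparable to $\sum_{i\geq0}2^{-2ni}\mathbf 1_{B(x,2^it)}$. For any fixed $t_0>0$, the terms with $2^it\geq t_0$ contribute $O(t^{2n})=o(\nu(w_Q))$. The statements for balls apply to the remaining terms.
\end{proof}

\section{Positive distributions with wave front set in an analytic cone}

All our results come from the following proposition. Note that parts $(b)$ and $(c)$ place no condition on the spectrum of the measure.

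\begin{proposition}\label{pro-main}
Let $\Lambda$ be an analytic cone in $\RR^n$ and let $\beta>\kappa(\Lambda)$.
\begin{itemize}
\item[$(a)$] There is $C>0$ such that
\begin{equation}\label{est-a}
\int_{|\xi|\leq\lambda}|\FF(\phi\nu)|^2d\xi\leq C\lambda^{\beta}\nu(w)^2,\qquad\nu\in\PP_{\Lambda},\ \lambda\geq1.
\end{equation}
\item[$(b)$] For each $p\in(1,2]$ there are an integer $R\geq2$ and a finite set $\Theta\subseteq\DD(\RR^n\backslash\Lambda)$ such that
\begin{equation}\label{est-b}
\Big(\sum_{Q\in\mathcal C_R}\nu(w_Q)^p\Big)^{1/p}\leq\frac12R^{(\beta-n)/q}\nu(w)+\sum_{\theta\in\Theta}|\nu(\FF\theta)|,\qquad\nu\in\PP.
\end{equation}
\item[$(c)$] There are $C>0$ and a closed cone $\Gamma$ with $\Gamma\cap\Lambda=\{0\}$ such that, for all finite positive measures $\nu$ and all $\lambda\geq1$,
\begin{equation*}
\int_{|\xi|\leq\lambda}|\FF\nu|^2d\xi\leq C\lambda^{\beta}\Big(\|\nu\|^2+\int_{\Gamma}|\FF\nu|^2d\xi\Big).
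\end{equation*}
\end{itemize}
\end{proposition}

\begin{proof}
We regard each part as a statement about all $\Lambda$ and $\beta$ in a given dimension. We prove $(a)\Rightarrow(b)\Rightarrow(c)$, and then obtain $(a)$ by induction on $n$. Throughout, $\kappa(\Lambda)<\beta_0<\beta$.

\underline{$(a)$ implies $(b)$.} Let $\nu\in\PP_{\Lambda}$. Since $\zeta\leq\phi$, Lemma \ref{lem-energy} and \eqref{est-a} with exponent $\beta_0$ bound the $\ell^2$ norm of $(\nu(\zeta w_Q))_{Q\in\mathcal C_R}$ by $CR^{(\beta_0-n)/2}\nu(w)$. Its $\ell^1$ norm is at most $C\nu(w)$. Hence
\begin{equation}\label{exact}
\Big(\sum_{Q\in\mathcal C_R}\nu(\zeta w_Q)^p\Big)^{1/p}\leq C_1R^{(\beta_0-n)/q}\nu(w),\qquad\nu\in\PP_{\Lambda},
\end{equation}
with $C_1$ independent of $R$. With $C$ as in \eqref{tails}, fix $R$ so large that
\begin{equation}\label{choiceR}
C_1R^{(\beta_0-n)/q}+CR^{-n}<\tfrac12R^{(\beta-n)/q}.
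\end{equation}
Let $\theta_1,\theta_2,\ldots$ be dense in $\DD(\RR^n\backslash\Lambda)$ for the topology of $\SSS(\RR^n)$. Suppose that, for every $i$, \eqref{est-b} with $\Theta=\{i\theta_1,\ldots,i\theta_i\}$ fails for some $\nu_i$, normalised by $\nu_i(w)=1$. The left side of \eqref{est-b} is bounded by \eqref{tails}, so $\nu_i(\FF\theta_l)\rightarrow0$ for each $l$. A subsequence therefore converges vaguely to some $\nu\in\PP_{\Lambda}$ with $\nu(w)\leq1$. Split $w_Q=\zeta w_Q+(1-\zeta)w_Q$. By \eqref{exact} and \eqref{tails}, the upper limit of the left side of \eqref{est-b} along the subsequence is at most the left side of \eqref{choiceR}. This is a contradiction.

\underline{$(b)$ implies $(c)$.} For a finite positive measure $\nu$ put
\begin{equation*}
T_j\nu(x):=R^{jn}\int w(R^j(y-x))d\nu(y).
\end{equation*}
Let $\widetilde\nu$ be the image of $\nu$ under $y\mapsto R^j(y-x)$. For $Q=R^{-1}(z+[0,1)^n)$ we have
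\begin{gather*}
\widetilde\nu(w_Q)=R^{-(j+1)n}T_{j+1}\nu(x+R^{-j-1}z),\qquad\widetilde\nu(w)=R^{-jn}T_j\nu(x),\\
\widetilde\nu(\FF\theta)=(2\pi)^nR^{-jn}\theta(R^{-j}D)\nu(x).
\end{gather*}
Applying \eqref{est-b} to $\widetilde\nu$ and taking $L^p$ norms in $x$, we get
\begin{equation}\label{recursion}
\|T_{j+1}\nu\|_{L^p}\leq\frac12R^{\beta/q}\|T_j\nu\|_{L^p}+C\sum_{\theta\in\Theta}\|\theta(R^{-j}D)\nu\|_{L^p},\qquad j\geq0.
\end{equation}
Take $p=2$ and let $\Gamma$ be the closed cone generated by the supports of the $\theta\in\Theta$. The last sum is at most $C\|\FF\nu\|_{L^2(\Gamma)}$. As $\beta>0$, iteration yields
\begin{equation*}
\|T_j\nu\|_{L^2}\leq CR^{j\beta/2}\big(\|\nu\|+\|\FF\nu\|_{L^2(\Gamma)}\big).
\end{equation*}
Since $\FF(T_j\nu)=\FF w(R^{-j}\cdot)\FF\nu$ and $\FF w\geq c>0$ near the origin, $(c)$ follows.

\underline{Proof of $(a)$.} If $\Lambda=\RR^n$, then $\beta>n$ and \eqref{spec} suffices. If $n=1$ and $\Lambda\neq\RR$, the spectrum of $\nu\in\PP_{\Lambda}$, being symmetric, lies in $\{0\}$, and again \eqref{spec} suffices. We may thus assume that $n\geq2$, that $\Lambda\neq\RR^n$ and that $(c)$ holds in dimension $n-1$.

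\textit{Step 1: hyperplanes.} We show that, uniformly in $\tau\in\mathbb S^{n-1}$,
\begin{equation}\label{hyper}
\int_{\tau^{\perp}\cap B(0,\lambda)}|\FF(\phi\nu)|^2d\mathcal H^{n-1}\leq C\lambda^{\beta_0}\nu(w)^2,\qquad\nu\in\PP_{\Lambda},\ \lambda\geq1.
\end{equation}
Fix $\tau_0$. Since $\kappa(\Lambda\cap\tau_0^{\perp})<\beta_0$, part $(c)$ in the space $\tau_0^{\perp}$ provides a closed cone $\Gamma\subseteq\tau_0^{\perp}$ with $\Gamma\cap\Lambda=\{0\}$. There is $c>0$ such that $\dist(O\xi,\Lambda)\geq c|\xi|$ for all $\xi\in\Gamma$ and all rotations $O$ close to the identity. The function $\xi\mapsto\FF(\phi\nu)(O\xi)$ on $\tau_0^{\perp}$ is the Fourier transform of a positive measure of mass $\nu(\phi)$, namely of an orthogonal projection of a rotation of $\phi\nu$. By \eqref{spec}, it is bounded by $C\nu(w)$ and vanishes at the points of $\Gamma$ with $|\xi|>1/(4c)$. So $(c)$ gives \eqref{hyper} for all $\tau=O\tau_0$ near $\tau_0$, and the compactness of the sphere completes the step.

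\textit{Step 2: columns of cubes.} Let $M\geq2$ be an integer and let $y=(y',y_n)$ be any orthonormal coordinates. The constants in this step and the next depend on neither. For $\nu\in\PP_{\Lambda}$ and $z'\in\{0,\ldots,M-1\}^{n-1}$ put
\begin{equation*}
t(z'):=\sum_{z_n=0}^{M-1}\int w(My-z)d\nu(y).
\end{equation*}
Split $\nu=\zeta\nu+(1-\zeta)\nu$. By \eqref{tails}, the second part contributes at most $CM^{-n}\nu(w)$ to $\|t\|_{\ell^2}$. For the first part we use $\zeta\leq\phi$ and $\sum_{z_n}w(My-z)\leq C\langle My'-z'\rangle^{1-2n}$, and apply Lemma \ref{lem-energy} to the projection of $\phi\nu$ onto $\RR^{n-1}$. Together with \eqref{hyper}, this gives
\begin{equation}\label{columns}
\|t\|_{\ell^2}\leq CM^{(\beta_0-n+1)/2}\nu(w).
\end{equation}

\textit{Step 3: almost flat graphs.} For a $1/M$-Lipschitz function $h$ on $\RR^{n-1}$ let
\begin{equation*}
\Sigma_j(h):=\{\xi\in\RR^n\,|\,|\xi'|\leq M^j+1,\ |\xi_n-h(\xi')|\leq1\}.
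\end{equation*}
Let $K_j$ be the least constant such that
\begin{equation}\label{defK}
\int_{[0,1)^n}|F|d\nu\leq K_j\|F\|_{L^2}\nu(w)
\end{equation}
for all $\nu\in\PP_{\Lambda}$, all such $h$ and all $F\in L^2(\RR^n)$ with spectrum in $\Sigma_j(h)$. Since $\Sigma_0(h)$ has bounded volume, $K_0\leq C$. We claim that
\begin{equation}\label{recK}
K_j\leq C_2M^{\beta_0/2}K_{j-1},\qquad j\geq1.
\end{equation}

For $z\in\ZZ^n$ put $F_z(y):=\phi(y)F((z+y)/M)$. The function $\widetilde h:=h(M\,\cdot)/M$ is $1/M$-Lipschitz, and the spectrum of $F_z$ lies in $M^{-1}\Sigma_j(h)+B(0,1/4)\subseteq\Sigma_{j-1}(\widetilde h)$. The image of $\nu$ under $y\mapsto My-z$ belongs to $\PP_{\Lambda}$. Applying \eqref{defK} to this measure and to $F_z$, and summing, we obtain
\begin{equation}\label{split}
\int_{[0,1)^n}|F|d\nu\leq K_{j-1}\sum_{z\in\{0,\ldots,M-1\}^n}\|F_z\|_{L^2}\int w(My-z)d\nu(y).
\end{equation}

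We now bound $\|F_z\|_{L^2}$ independently of $z_n$. Write $F=\sum_{b\in\ZZ^{n-1}}F^b$, where $\FF F^b$ is the restriction of $\FF F$ to $\{\xi'\in M(b+[0,1)^{n-1})\}$. On the spectrum of $(F^b)_z$ we have $\xi'\in b+[-1/4,5/4]^{n-1}$. These sets have bounded overlap, so $\|F_z\|^2_{L^2}\leq C\sum_b\|(F^b)_z\|^2_{L^2}$. Because $h$ is $1/M$-Lipschitz, $\xi_n$ stays in an interval of length $2+\sqrt n$ on the spectrum of $F^b$. Bernstein's inequality in the last variable then gives, for a.e. $x'$ and all $x_n$,
\begin{equation*}
\sum_b|F^b(x',x_n)|^2\leq CH(x'),\qquad H(x'):=\sum_b\int_{\RR}|F^b(x',s)|^2ds.
\end{equation*}
Notice that $\int H=\|F\|^2_{L^2}$. With $\Phi(y'):=\int\phi(y)^2dy_n$, it follows that
\begin{equation*}
\|F_z\|_{L^2}^2\leq e(z')^2:=C\int\Phi(y'-z')H(y'/M)dy',\qquad\sum_{z'}e(z')^2\leq CM^{n-1}\|F\|^2_{L^2}.
\end{equation*}
The right side of \eqref{split} is at most $K_{j-1}\sum_{z'}e(z')t(z')$. The Cauchy--Schwarz inequality and \eqref{columns} prove \eqref{recK}. We now fix $M$ so large that $C_2M^{\beta_0/2}\leq M^{\beta/2}$. Then $K_j\leq CM^{j\beta/2}$ in every orthonormal coordinate system.

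\textit{Step 4: the whole cone.} Apply Lemma \ref{lem-flat} with this $M$. Given $\lambda\geq1$, let $j$ be the least integer with $M^j\geq2\lambda$, and dilate the graphs by $M^j$. By \eqref{spec}, $B(0,\lambda)\cap\supp\FF(\phi\nu)$ is covered by sets $\Sigma=\Sigma_j(h)$, each in its own coordinates, whose number does not depend on $\lambda$. If $F\in L^2(\RR^n)$ has spectrum in $\Sigma$, then \eqref{defK} for the translates of $F$ and $\nu$, and the inequality $w(\cdot-z)\leq C\langle z\rangle^{2n}w$, give
\begin{equation*}
\Big|\int\overline F\phi\,d\nu\Big|\leq K_j\|F\|_{L^2}\sum_{z\in\ZZ^n}\nu(w(\cdot-z))\sup_{z+[0,1)^n}\phi\leq CK_j\|F\|_{L^2}\nu(w).
\end{equation*}
By duality, $\|\FF(\phi\nu)\|_{L^2(\Sigma)}\leq C\lambda^{\beta/2}\nu(w)$. Summing over the sets $\Sigma$ proves \eqref{est-a}.
\end{proof}

The first consequence is that, for positive distributions of low enough order of regularity, the directions in $L$ are removable.

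\begin{theorem}\label{thm-pos}
Let $L\subseteq U\times(\RR^n\backslash\{0\})$ be a closed conic set with analytic fibres, let $1<p\leq2$ and let $r<-\kappa(L)/q$. Then every positive $u\in\DD'^{r,p}_L(U)$ belongs to $W^{r,p}_{\loc}(U)$.
\end{theorem}

\begin{proof}
Fix $x_0\in U$. Take $R$ and $\Theta$ from Proposition \ref{pro-main}$(b)$ with $\Lambda=L_{x_0}$ and $\beta=-rq$, and take $\psi$ as in \eqref{psi} with $K=\bigcup_{\theta\in\Theta}\supp\theta$. It is enough to show that
\begin{equation}\label{apriori}
\|\nu\|_{W^{r,p}}\leq C\big(\|\nu\|_{L^1}+\|\psi(D)\nu\|_{W^{r,p}}\big),\qquad0\leq\nu\in\DD(\RR^n).
\end{equation}
Indeed, if $\varphi\geq0$ is supported close to $x_0$, then \eqref{apriori} shows that the mollifications of $\varphi u$ are bounded in $W^{r,p}(\RR^n)$.

Put $A_j:=R^{jr}T_j\nu$, $B_j:=R^{jr}\sum_{\theta\in\Theta}|\theta(R^{-j}D)\nu|$ and
\begin{equation*}
X:=\Big(\sum_{j\geq0}\|A_j\|_{L^p}^p\Big)^{1/p}<\infty,\qquad Y:=\|\psi(D)\nu\|_{W^{r,p}}.
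\end{equation*}
Positivity gives $B_j\leq CA_j$, and also $|\Delta_l\nu|\leq CT_j\nu$ for $R^j\leq2^l<R^{j+1}$. Since $B^r_{p,p}\subseteq W^{r,p}$ for $p\leq2$, the latter implies $\|\nu\|_{W^{r,p}}\leq CX$.

Let $G>0$ be the kernel of $\langle D\rangle^r$. For $|x|\leq1$, both $G(x)$ and $\sum_jR^{j(n+r)}w(R^jx)$ are comparable to $|x|^{-n-r}$, $\log(2/|x|)$ or $1$, according as $n+r$ is positive, zero or negative. For $|x|\geq1$ the sum is at most $Cw\leq CG*w$. Consequently
\begin{equation*}
\Big\|\sum_jB_j\Big\|_{L^p}\leq C\Big\|\sum_jA_j\Big\|_{L^p}\leq C\|G*\nu\|_{L^p}\leq CX.
\end{equation*}
On the other hand, $\theta(R^{-j}D)\nu=\theta(R^{-j}D)\psi(D)\nu$. Thus $\sup_jB_j$ is dominated by the Hardy--Littlewood maximal function of $\langle D\rangle^r\psi(D)\nu$, and its $L^p$ norm is at most $CY$. By H\"older's inequality,
\begin{equation*}
\sum_j\|B_j\|_{L^p}^p\leq\int(\sup_jB_j)^{p-1}\sum_jB_j\,dx\leq CY^{p-1}X.
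\end{equation*}
Finally, \eqref{recursion} reads $\|A_{j+1}\|_{L^p}\leq\frac12\|A_j\|_{L^p}+C\|B_j\|_{L^p}$. Hence $X\leq C(\|\nu\|_{L^1}+Y^{1/q}X^{1/p})$, and \eqref{apriori} follows from Young's inequality.
\end{proof}

\begin{remark}\label{rem-flat}
Let $L=U\times(\Lambda\backslash\{0\})$ and let $W\subseteq\Lambda$ be a subspace of dimension $\kappa=\kappa(\Lambda)\geq1$. The Lebesgue measure on a translate of $W^{\perp}$ which meets $U$ belongs to $\DD'_L(U)$ and has dimension $n-\kappa$. It lies in $W^{r,p}_{\loc}(U)$ only for $r<-\kappa/q$. So for these sets $L$ the condition on $r$ is necessary as well as sufficient.
\end{remark}

\begin{remark}\label{rem-p}
For each $p>2$ the theorem fails in high dimensions. Let $n\geq5$ and $1<\beta<(n-2)/2$. Let $\omega\neq0$ be an even positive measure with smooth compactly supported density on the light cone $\{\xi_n^2=|\xi'|^2\}\backslash\{0\}$. This cone has $n-2$ nonvanishing principal curvatures, so $|\FF\omega(x)|\leq C\langle x\rangle^{-(n-2)/2}$ \cite{Lit}. The function
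\begin{equation*}
h(x):=\int_0^{\infty}t^{\beta-1}\FF\omega(tx)dt
\end{equation*}
is therefore real, continuous for $x\neq0$ and homogeneous of degree $-\beta$, and its spectrum lies in the light cone. Its average over all rotations is $c|x|^{-\beta}$, and pairing with a Gaussian shows that $c>0$. Approximating the average by a Riemann sum, uniformly on $\mathbb S^{n-1}$, we obtain a function $u$ comparable to $|x|^{-\beta}$ whose spectrum lies in a finite union $\Lambda$ of rotated light cones. This is an algebraic cone with $\kappa(\Lambda)=1$.

The integral of $u$ over $B(0,t)$ is of size $t^{n-\beta}$, which is much larger than $t^{n-1}$. Testing against a bump function at scale $t$ shows that $u\in W^{r,p}_{\loc}$, $r<0$, forces $r\leq n/p-\beta$. If $p>2(n-1)/(n-4)$, we can choose $\beta$ with $n/p-\beta<-1/q$.
\end{remark}

\section{The Hausdorff dimension of measures with prescribed microregularity}

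Near almost every point, a vector measure looks like a constant multiple of its total variation. The next lemma shows that this is all one needs in order to iterate \eqref{est-b}.

\begin{lemma}\label{lem-dim}
Let $1<p\leq2$ and assume that \eqref{est-b} holds for some $\beta$, $R$ and $\Theta$. Put $\rho:=R^{(\beta-n)/q}$. Let $\nu$ be a finite positive measure, and let the numbers $e_Q\geq0$ satisfy $\|(e_Q)_{Q\in\QQ_j}\|_{\ell^p}\leq C\rho^j$. Let $X$ be the set of points $x$ such that
\begin{equation}\label{good}
\sum_{\theta\in\Theta}|\nu((\FF\theta)_Q)|\leq e_Q+\frac{\rho}2\nu(w_Q)
\end{equation}
whenever $x\in Q\in\QQ_j$ and $j$ is large enough. Then $\nu(A\cap X)=0$ for every Borel set $A$ with $\dim_HA<n-\beta$.
\end{lemma}

\begin{proof}
It suffices to treat the set $X_J$ of points for which \eqref{good} holds for all $j\geq J$. Let $b_j<\infty$ be the $\ell^p$ norm of the numbers $\nu(w_Q)$, where $Q$ runs through the cubes of $\QQ_j$ which meet $X_J$. For such a cube with $j\geq J$, the rescaled inequality \eqref{est-b} and \eqref{good} give
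\begin{equation*}
\Big(\sum_{Q'\mbox{\scriptsize\ child of }Q}\nu(w_{Q'})^p\Big)^{1/p}\leq\rho\,\nu(w_Q)+e_Q.
\end{equation*}
If a cube meets $X_J$, so does its parent. Hence $b_{j+1}\leq\rho b_j+C\rho^j$, and $b_j\leq C'(j+1)\rho^j$ for $j\geq J$.

Let $\dim_HA<t<n-\beta$. For any $J'\geq J$, the set $A$ can be covered by cubes from $\bigcup_{j\geq J'}\QQ_j$, with at most $R^{jt}$ of them in $\QQ_j$. By H\"older's inequality,
\begin{equation*}
\nu(A\cap X_J)\leq C\sum_{j\geq J'}R^{jt/q}b_j\leq C\sum_{j\geq J'}(j+1)R^{j(t+\beta-n)/q},
\end{equation*}
which tends to $0$ as $J'\rightarrow\infty$.
\end{proof}

For $L=\emptyset$, the following result is the classical bound for the dimension of a measure of finite energy. It says that the energy need not be controlled in the directions of $L$.

\begin{theorem}\label{thm-wf}
Let $L\subseteq U\times(\RR^n\backslash\{0\})$ be a closed conic set with analytic fibres, let $1<p\leq2$ and let $\beta\geq\kappa(L)$. Every complex measure $\mu\in\DD'^{-\beta/q,p}_L(U)$ satisfies $\dim\mu\geq n-\beta$. In particular, $WF(\mu)\subseteq L$ implies $\dim\mu\geq n-\kappa(L)$.
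\end{theorem}

\begin{proof}
The spaces increase with $\beta$, so we may assume that $\beta>\kappa(L)$. Fix $x_0\in U$, choose $R$, $\Theta$ and $\psi$ as in the proof of Theorem \ref{thm-pos}, and let $\varphi$ be a cut-off with small support which equals $1$ near $x_0$. Write $\varphi\mu=v\nu$ with $\nu=|\varphi\mu|$ and $|v|=1$, and put
\begin{equation*}
e_Q:=\sum_{\theta\in\Theta}|\langle\varphi\mu,(\FF\theta)_Q\rangle|=\sum_{\theta\in\Theta}|\langle\psi(D)(\varphi\mu),(\FF\theta)_Q\rangle|.
\end{equation*}
Since $\psi(D)(\varphi\mu)\in W^{-\beta/q,p}(\RR^n)$, \eqref{sample} gives the bound on $e_Q$ required in Lemma \ref{lem-dim}. Furthermore,
\begin{equation*}
\sum_{\theta\in\Theta}|\nu((\FF\theta)_Q)|\leq e_Q+C\int w_Q|v-v(x)|d\nu.
\end{equation*}
By Lemma \ref{lem-leb}, $\nu$-a.e. $x$ belongs to the set $X$ of Lemma \ref{lem-dim}. Thus $\dim(\varphi\mu)\geq n-\beta$, and a countable covering of $U$ finishes the proof.
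\end{proof}

We come to the main result. Here the cone depends on the direction of the measure at each point, and this dependence is merely measurable.

\begin{theorem}\label{thm-pde}
Let $m\geq1$ and let $A_{\alpha}:U\rightarrow\CC^{d'\times d}$, $|\alpha|=m$, be locally bounded Borel maps. Let $\mu=v|\mu|$ be a $\CC^d$-valued measure on $U$ such that $\sum_{|\alpha|=m}\partial^{\alpha}(A_{\alpha}\mu)$ is a distribution of order at most $m-1$. Put
\begin{equation*}
P_x(\xi):=\sum_{|\alpha|=m}\xi^{\alpha}A_{\alpha}(x)v(x),\qquad\Lambda_x:=\{\xi\in\RR^n\,|\, P_x(\xi)=0\}.
\end{equation*}
Then, for each $k\in\{0,\ldots,n\}$, the restriction of $\mu$ to $\{x\in U\,|\,\kappa(\Lambda_x)\leq k\}$ has dimension at least $n-k$.
\end{theorem}

\begin{remark}
Let $\mathcal A$ be a constant coefficient system with principal symbol $\mathbb A$, and let $\ell^*$ be the least dimension of a subspace $V$ for which some vector $v\neq0$ satisfies $\mathbb A(\xi)v=0$ for all $\xi\in V^{\perp}$. For real measures, only real vectors $v$ are counted. The theorem shows that
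\begin{equation*}
\mathcal A\mu=0\quad\Longrightarrow\quad\dim\mu\geq\ell^*.
\end{equation*}
This is the conjecture from \cite{ADHR,Rai}. If $\mathcal A$ is homogeneous, equality holds for $v$ times the Lebesgue measure on $V$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm-pde}]
After multiplying $\mu$ by a nonnegative cut-off, we may assume that $\mu$ has compact support and that
\begin{equation}\label{pde}
\sum_{|\alpha|=m}\partial^{\alpha}(A_{\alpha}\mu)=\sum_{|\alpha|<m}\partial^{\alpha}\sigma_{\alpha}
\end{equation}
on $\RR^n$, with finite vector measures $\sigma_{\alpha}$. Put $\nu:=|\mu|$ and fix $\beta>k$.

Let $\mathcal V$ be the set of $\CC^{d'}$-valued forms of degree $m$ whose real zero set contains no subspace of dimension $k+1$. It is open, by the compactness of the Grassmannian, so the set in the statement is a Borel set. For $P\in\mathcal V$, Proposition \ref{pro-main}$(b)$ with $p=2$ gives $R$ and $\Theta$ for which \eqref{est-b} holds and $P$ has no zeros on $K:=\bigcup_{\theta\in\Theta}\supp\theta$. The forms without zeros on $K$ make up an open neighbourhood of $P$, and countably many such neighbourhoods cover $\mathcal V$. By Lemma \ref{lem-dim} with $e_Q=0$, and since $\beta>k$ is arbitrary, it is enough to fix one pair $(R,\Theta)$ and prove the following: for $\nu$-a.e. $x$ such that $P_x$ has no zeros on $K$, and for every $\theta\in\Theta$,
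\begin{equation}\label{small}
\nu((\FF\theta)_Q)=o(\nu(w_Q)),\qquad x\in Q\in\QQ_j,\ j\rightarrow\infty.
\end{equation}

Take such an $x$ at which Lemma \ref{lem-leb} applies to all the functions $A_{\alpha}v$ and all the measures $|\sigma_{\alpha}|$. The Schwartz function $g:=\FF(i^m\theta\overline{P_x}/|P_x|^2)$ satisfies
\begin{equation*}
\sum_{|\alpha|=m}A_{\alpha}(x)v(x)\cdot\partial^{\alpha}g=\FF\theta.
\end{equation*}
Testing \eqref{pde} against $g_Q$ gives
\begin{equation*}
\sum_{|\alpha|=m}\int(\partial^{\alpha}g)_Q\cdot A_{\alpha}v\,d\nu=\sum_{|\alpha|<m}(-R^{-j})^{m-|\alpha|}\sigma_{\alpha}((\partial^{\alpha}g)_Q).
\end{equation*}
Freezing $A_{\alpha}v$ at $x$ on the left, we find that
\begin{equation*}
|\nu((\FF\theta)_Q)|\leq C_x\sum_{|\alpha|=m}\int w_Q|A_{\alpha}v-A_{\alpha}(x)v(x)|d\nu+C_xR^{-j}\sum_{|\alpha|<m}|\sigma_{\alpha}|(w_Q).
\end{equation*}
This proves \eqref{small}.
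\end{proof}

\begin{remark}\label{rem-smooth}
Theorem \ref{thm-wf} is false for general closed cones, and even for semialgebraic ones. In $\RR^4$ consider the form $N(\xi):=\xi_1^3+2\xi_2^3+7\xi_3^3+14\xi_4^3$. The cubes modulo $7$ are $0$ and $\pm1$, so an integer zero of $N$ has all its coordinates divisible by $7$. Hence $|N|\geq1$ on $\ZZ^4\backslash\{0\}$.

For large $D$, a product of Jackson kernels gives a trigonometric polynomial $g\geq0$ with mean $1$ and frequencies in $[-D,D]^4$ such that the mean of $(1-\cos x_i)g$ is $O(D^{-2})$ for each $i$. Let $M$ be an odd integer between $C_0D^3$ and $2C_0D^3$, where $C_0$ is a large absolute constant, and let $\nu$ be the Riesz product $\prod_{j\geq0}g(M^jx)$. Each nonzero frequency of $\nu$ has the form $M^J(b+e)$ with $b\in\ZZ^4\backslash\{0\}$, $|b|\leq2D$ and $|e|\leq4D/M$. For these, $|N(b+e)|\geq1-CD^3/M\geq1/2$. So the spectrum of $\nu$ lies in a cone
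\begin{equation*}
\Lambda=\{\xi\,|\,|N(\xi)|\geq c_D|\xi|^3\},\qquad c_D>0.
\end{equation*}
Being odd, $N$ has a non-trivial zero in every two-dimensional subspace. Thus $\kappa(\Lambda)=1$.

Regard $\nu$ as a probability measure on the torus, and let $\|x\|$ be the distance from $x$ to $2\pi\ZZ^4$. The Fourier coefficients of $\nu$ at $\pm M^je_i$ equal those of $g$ at $\pm e_i$, so $\int\|M^jx\|^2d\nu\leq CD^{-2}$. The set $E_J$ on which $\sum_{j<J}\|M^jx\|^2\leq2CJD^{-2}$ therefore has measure at least $1/2$. Expand $x=2\pi\sum_{j\geq0}d_jM^{-j-1}$ with digits $d_j\in\ZZ^4\cap(-M/2,M/2)^4$. Then $|d_j|\leq M\|M^jx\|+1$, so for $x\in E_J$ the vector $(d_0,\ldots,d_{J-1})$ lies in a ball of $\RR^{4J}$ of radius $C\sqrt JM/D$. By comparing volumes, $E_J$ is covered by $(C'M/D)^{4J}$ cubes of side $2\pi M^{-J}$. The set $\limsup_JE_J$ has measure at least $1/2$ and Hausdorff dimension at most $4\log(C'M/D)/\log M$. This tends to $8/3$ as $D\rightarrow\infty$, whereas $n-\kappa(\Lambda)=3$.
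\end{remark}

\section{The pullback at the endpoint $p=1$}

Let $\mathbb K$ be $\RR$ or $\CC$, and let $a:\RR^n\backslash\{0\}\rightarrow\CC^{d'\times d}$ be real analytic and positively homogeneous of degree $0$. Put $\Omega:=\{\xi\neq0\,|\, a(\xi)\neq0\}$ and, for unit vectors $v\in\mathbb K^d$,
\begin{equation*}
\Lambda_v:=\{0\}\cup\{\xi\neq0\,|\, a(\xi)v=0\},\qquad\kappa(a):=\max_v\kappa(\Lambda_v).
\end{equation*}
A potential of order $s$ of a general finite measure need not have an integrable trace on a set of codimension $s$. It does have one if $s>\kappa(a)$ and the measure satisfies $a(D)\mu=0$ up to a slightly more regular error.

\begin{theorem}\label{thm-trace}
Let $\kappa(a)<s\leq n$. There is $\psi\in\XX_0(\RR^n)$, supported in $\Omega$, with the following property. For every bounded set $\mathcal B\subseteq S^{-s}_{1,0}$ of symbols independent of $x$ there is $C>0$ such that
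\begin{equation}\label{trace}
\sum_{l\geq0}\int\sup_{b\in\mathcal B}|b(D)\Delta_l\mu|\,d\sigma\leq C\big(\|\mu\|+\|(\psi a)(D)\mu\|_{B^0_{1,1}}\big)
\end{equation}
for all finite $\mathbb K^d$-valued measures $\mu$ and all positive measures $\sigma$ which satisfy $\sigma(B(x,t))\leq t^{n-s}$ for $x\in\RR^n$ and $0<t\leq1$.
\end{theorem}

\begin{proof}
Fix $\kappa(a)<\beta_0<\beta<s$. Let $\gamma_t$ be the Gaussian with $\FF\gamma_t(\xi)=e^{-t^2|\xi|^2}$, and choose $C_0$ such that $w\leq C_0\gamma_t*w$ for $1/2\leq t\leq1$. Given $R\geq2$, put $\rho:=R^{(\beta-n)/2}$, $t_R:=(1-R^{-2})^{1/2}$ and
\begin{equation*}
\delta(\mu):=\int w\big(\gamma_{t_R}*|\mu|-|\gamma_{t_R}*\mu|\big)dx\geq0.
\end{equation*}

\noindent\textbf{Claim.} There are an integer $R\geq2$, a constant $C$ and a finite set $\Theta\subseteq\DD(\Omega;\CC^{d'})$ such that every $\mathbb K^d$-valued measure $\mu$ with $|\mu|\in\PP$ satisfies
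\begin{equation}\label{claim}
\Big(\sum_{Q\in\mathcal C_R}|\mu|(w_Q)^2\Big)^{1/2}\leq\frac{\rho}{C_0}|\mu|(w)+C\delta(\mu)+\sum_{\vartheta\in\Theta}|\mu(\FF({}^ta\vartheta))|.
\end{equation}

Granting this for the moment, choose $\psi$ as in \eqref{psi} for the cone $\RR^n\backslash\Omega$ and $K=\bigcup_{\vartheta\in\Theta}\supp\vartheta$. Let $\mu$ be finite and put
\begin{equation*}
\mu_j:=\gamma_{R^{-j}}*\mu=\gamma_{t_RR^{-j}}*\mu_{j+1},\qquad D_j:=\gamma_{t_RR^{-j}}*|\mu_{j+1}|-|\mu_j|\geq0.
\end{equation*}
For $Q\in\QQ_j$ let $m(Q):=\int w_Q|\mu_j|dx$. Apply \eqref{claim} to the image $\widetilde\mu$ of $\mu_{j+1}dx$ under the map $y\mapsto R^jy-z$ which takes $Q$ to $[0,1)^n$. We have $\delta(\widetilde\mu)=\int w_QD_j\,dx$ and $|\widetilde\mu|(w)\leq C_0(m(Q)+\delta(\widetilde\mu))$. Using also the homogeneity of $a$, we obtain
\begin{equation}\label{tree}
\Big(\sum_{Q'\mbox{\scriptsize\ child of }Q}m(Q')^2\Big)^{1/2}\leq\rho\,m(Q)+d(Q),
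\end{equation}
where
\begin{equation*}
d(Q):=C\int w_QD_j\,dx+\sum_{\vartheta\in\Theta}|\langle(\psi a)(D)\mu_{j+1},(\FF\vartheta)_Q\rangle|.
\end{equation*}
Put $d_j:=\sum_{Q\in\QQ_j}d(Q)$. The integrals $\int D_j\,dx=\|\mu_{j+1}\|_{L^1}-\|\mu_j\|_{L^1}$ telescope, and the remaining terms are controlled by \eqref{sample} with $p=1$. Therefore
\begin{equation}\label{sumd}
\sum_{j\geq0}d_j\leq C\big(\|\mu\|+\|(\psi a)(D)\mu\|_{B^0_{1,1}}\big).
\end{equation}

Fix $J\geq0$. For $Q\in\QQ_j$ with $j\leq J$, let $S(Q)$ be the $\ell^2$ norm of the numbers $\sigma(Q')$, where $Q'\in\QQ_J$ and $Q'\subseteq Q$. Then
\begin{equation*}
S(Q)^2\leq\sigma(Q)\max_{Q'}\sigma(Q')\leq CR^{-(j+J)(n-s)}.
\end{equation*}
Put $Z_j:=\sum_{Q\in\QQ_j}m(Q)S(Q)$. Clearly $Z_0\leq CR^{-J(n-s)/2}\|\mu\|$. The Cauchy--Schwarz inequality over the children of each cube and \eqref{tree} give
\begin{equation*}
Z_{j+1}\leq\rho Z_j+CR^{-(j+J)(n-s)/2}d_j,\qquad j<J.
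\end{equation*}
Iterating up to $Z_J$, we arrive at
\begin{equation}\label{level}
R^{J(n-s)}\sum_{Q\in\QQ_J}m(Q)\sigma(Q)\leq CR^{J(\beta-s)/2}\|\mu\|+C\sum_{j<J}R^{(J-j)(\beta-s)/2}d_j.
\end{equation}

Let $R^J\leq2^l<R^{J+1}$ and $b\in\mathcal B$. Dividing the symbol of $b(D)\Delta_l$ by $\FF\gamma_{R^{-J}}$, we see that $b(D)\Delta_l\mu$ is the convolution of $\mu_J$ with a kernel bounded by $CR^{J(n-s)}w(R^J\cdot)$. Thus $|b(D)\Delta_l\mu|\leq CR^{J(n-s)}m(Q)$ on each $Q\in\QQ_J$. Since $\beta<s$, summing \eqref{level} over $J$ and using \eqref{sumd} proves \eqref{trace}.

\medskip
\noindent\textbf{Proof of Claim.} We first check that \eqref{est-a}, with exponent $\beta_0$, holds for all the cones $\Lambda_v$ with one constant. For a unit vector $v_0$, let $\Gamma$ be the cone given by Proposition \ref{pro-main}$(c)$ for $\Lambda_{v_0}$. There is $c>0$ such that $\dist(\xi,\Lambda_v)\geq c|\xi|$ for $\xi\in\Gamma$ and $v$ near $v_0$. Part $(c)$ applied to $\phi\nu$, together with \eqref{spec}, gives a constant valid for these $v$. The compactness of the unit sphere of $\mathbb K^d$ does the rest. Hence \eqref{exact} with $p=2$ holds with $C_1$ independent of $v$, and we fix $R$ such that
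\begin{equation}\label{choiceR2}
C_1R^{(\beta_0-n)/2}+CR^{-n}<\rho/C_0,
\end{equation}
with $C$ as in \eqref{tails}.

Suppose that the Claim fails for this $R$. As in the proof of Proposition \ref{pro-main}$(b)$, we find measures $\mu^i$ with $|\mu^i|(w)=1$ for which the left side of \eqref{claim} exceeds $\rho/C_0$, while $\delta(\mu^i)\rightarrow0$ and $\mu^i(\FF({}^ta\vartheta))\rightarrow0$ for all $\vartheta\in\DD(\Omega;\CC^{d'})$. Along a subsequence, $\mu^i\rightarrow\mu$ and $|\mu^i|\rightarrow\nu$ vaguely, where $|\mu|\leq\nu$ and $\nu(w)\leq1$. Fatou's lemma gives $\gamma_{t_R}*\nu=|\gamma_{t_R}*\mu|$. The Gaussian is strictly positive, so equality in the triangle inequality forces $\mu=v\nu$ for a constant unit vector $v$.

Given $\theta\in\DD(\RR^n\backslash\Lambda_v)$, take $\vartheta:=\theta\,\overline{av}/|av|^2$. Then $\nu(\FF\theta)=\mu(\FF({}^ta\vartheta))=0$, so $\nu\in\PP_{\Lambda_v}$. By \eqref{exact} and \eqref{tails}, the upper limit of the left side of \eqref{claim} along the subsequence is at most the left side of \eqref{choiceR2}, a contradiction.
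\end{proof}

\begin{remark}
Let $\kappa(a)<s<n$, let $\mu\in L^1\cap L^{\infty}$ satisfy $a\FF\mu=0$, and let $\sigma(B(x,t))\leq t^{n-s}$ for all $x$ and all $t>0$. Applied to dilates, \eqref{trace} bounds $\|(\varepsilon^2-\Delta)^{-s/2}\mu\|_{L^1(\sigma)}$ by $C\|\mu\|_{L^1}$, uniformly in $\varepsilon>0$. By Fatou's lemma,
\begin{equation*}
\int|(-\Delta)^{-s/2}\mu|\,d\sigma\leq C\|\mu\|_{L^1}.
\end{equation*}
For divergence free fields $\kappa(a)=n-1$, and we recover the inequality of \cite{RSS}.
\end{remark}

We can now treat the case $p=1$, $r_1=0$, $r_2=n-k$ of the pullback problem in \cite{PPT}. The set $L$ is allowed to meet $\mathcal N_f$.

\begin{theorem}\label{thm-pull}
Let $O\subseteq\RR^m$ be open and let $f:O\rightarrow U$ be a smooth map whose rank is everywhere at least $k$, where $k<n$. Put $s:=n-k$ and $E:=B^s_{1,1}(\RR^n)$. Let $L$ be a closed conic set with analytic fibres and $\kappa(L)<s$. Suppose that $u\in\DD'^E_L(U)$ and that $\langle D\rangle^s(\varphi u)$ is a finite measure for every $\varphi\in\DD(U)$. Let $\chi\in\DD(\RR^n)$ have integral $1$ and put $\chi_{\varepsilon}:=\varepsilon^{-n}\chi(\cdot/\varepsilon)$. Then
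\begin{equation*}
f^*u:=\lim_{\varepsilon\rightarrow0}(\chi_{\varepsilon}*u)\circ f
\end{equation*}
exists in $L^1_{\loc}(O)$ and does not depend on $\chi$.
\end{theorem}

\begin{proof}
Fix $x_0\in O$ and let $a$ be an analytic map which defines the cone $L_{f(x_0)}$, regarded as a matrix with one column. Then $\kappa(a)<s$, and we take $\psi$ from Theorem \ref{thm-trace}. Choose $\varphi\in\DD(U)$, equal to $1$ near $f(x_0)$, with $(\supp\varphi\times\supp\psi)\cap L=\emptyset$, and put $\mu:=\langle D\rangle^s(\varphi u)$. The entries of $\psi a$ belong to $\XX_0(\RR^n)$, so $(\psi a)(D)\mu\in B^0_{1,1}$.

Let $K$ be a small closed ball about $x_0$ and let $\sigma$ be the image under $f$ of the Lebesgue measure on $K$. Some $k$ components of $f$ are part of a coordinate system near $K$, whence $\sigma(B(y,t))\leq Ct^k$. The symbols $b_{\varepsilon}(\xi):=\FF\chi(\varepsilon\xi)\langle\xi\rangle^{-s}$, $0\leq\varepsilon\leq1$, form a bounded subset of $S^{-s}_{1,0}$. For small $\varepsilon$ we have $\chi_{\varepsilon}*u=\sum_lb_{\varepsilon}(D)\Delta_l\mu$ on $f(K)$. As $\varepsilon\rightarrow0$, the $l$-th term tends pointwise to $\Delta_l(\varphi u)$. By \eqref{trace} and dominated convergence, $\chi_{\varepsilon}*u\rightarrow\sum_l\Delta_l(\varphi u)$ in $L^1(\sigma)$. This is the required convergence in $L^1(K)$.
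\end{proof}

\begin{remark}\label{rem-sharp}
Theorem \ref{thm-trace} fails whenever $0<s\leq\kappa:=\kappa(a)$. Choose $v$ and a subspace $W\subseteq\Lambda_v$ of dimension $\kappa$. Let $\nu_0$ be the Lebesgue measure on $W^{\perp}$ and put $\mu:=v\phi\nu_0$. For any $\psi\in\XX_0(\RR^n)$, the symbol $\psi av$ vanishes on $W$. It can therefore be written as $\sum_i\xi_ib_i(\xi)$, where the $\xi_i$ are coordinates along $W^{\perp}$ and $b_i\in S^{-1}_{1,0}$. Each $\partial_i(\phi\nu_0)$ is a finite measure, so the right side of \eqref{trace} is finite.

On the other hand, for large $l$ we have $|\langle D\rangle^{-s}\Delta_l\mu|\geq c2^{l(\kappa-s)}$ at the points of $B(0,1)$ within distance $c2^{-l}$ of $W^{\perp}$. Let $\sigma$ be a small multiple of $\nu_0$ if $s=\kappa$, and of $\dist(x,W^{\perp})^{-s}dx$ if $s<\kappa$. Then $\sigma$ satisfies the growth condition, and the terms on the left of \eqref{trace} do not tend to $0$.

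In the same way, Theorem \ref{thm-pull} fails for $L=\RR^n\times(\Lambda\backslash\{0\})$ as soon as $\Lambda$ contains a subspace $W$ of dimension $s$. One takes for $f$ a parametrisation of $W^{\perp}$ and $u=\langle D\rangle^{-s}(\phi\nu_0)$, which blows up logarithmically along $W^{\perp}\cap B(0,1)$.
\end{remark}

A simple instance of the results is the equation $(\partial_1^3+\partial_2^3+\partial_3^3)\mu=0$ in an open subset of $\RR^3$. Every two-dimensional subspace contains a characteristic direction, so restriction to planes only gives $\dim\mu\geq1$. No such subspace lies in the characteristic cone, so $\kappa=1$. It follows that every measure which solves the equation has dimension at least $2$, and that every positive solution belongs to $H^r_{\loc}$ for all $r<-1/2$. Moreover, if $\Delta u=\mu$ for such a measure, then $u$ has a locally integrable pullback to every immersed curve.

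\end{document}
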